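\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bbar}{\begin{pmatrix}}
\newcommand{\ebar}{\end{pmatrix}}
\newcommand{\dd}{\textup{d}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\SSS}{{\mathbb S}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Algebraic CMC surfaces]{Algebraic constant mean curvature surfaces: the non-existence of higher genus examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schwarz's solution of the Bj\"orling problem yields many algebraic minimal surfaces in $\E^3$. We show that other constant mean curvature (CMC) surfaces are very rarely algebraic. No closed immersed CMC surface of genus at least two in $\E^3$, $\SSS^3$ or $\HH^3$ is algebraic. Without any assumption of completeness or regularity, an algebraic CMC surface in $\SSS^3$ is part of a round sphere or an immersed torus, and a non-minimal one in $\E^3$ is part of a round sphere, a round cylinder or an immersed torus. In particular, the equator and the Clifford torus are the only closed embedded algebraic minimal surfaces in $\SSS^3$. The proof extends the loop group frame to a product of two discs, and studies the normalized potential based at an umbilic.
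\end{abstract}

\maketitle

\section{Introduction}
Regard the space forms of curvature $c=0,1,-1$ as $\E^3$, $\SSS^3\subset\R^4$ and $\HH^3\subset\R^{3,1}$. A surface in one of them is \emph{algebraic} if it lies in the zero set of a real polynomial which does not vanish on the whole space form. Our subject is this question:

\begin{problem}\label{problem1}
Let $H^2+c>0$. Which surfaces of constant mean curvature (CMC) $H$ are algebraic?
\end{problem}

For minimal surfaces in $\E^3$, where $H^2+c=0$, examples abound. Schwarz's formula solves Bj\"orling's problem by one integration, and the solution is algebraic whenever the data and this integral are. Brander and Dorfmeister \cite{BD} solved the Bj\"orling problem for $H\neq0$, with an Iwasawa decomposition of a loop group in place of the real part in Schwarz's formula. Problem \ref{problem1} asks when the outcome of such a construction can still be described by a polynomial equation.

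The question goes back to Hsiang \cite{hsiang}, who raised the problems of classifying algebraic minimal cones, and of deciding whether closed minimal hypersurfaces of spheres are algebraic. Lawson \cite{lawson} found infinitely many algebraic minimal tori immersed in $\SSS^3$, together with embedded minimal surfaces $\xi_{k,l}$ of every genus. Algebraic minimal surfaces of degree three in $\SSS^3$ were classified by Perdomo \cite{perdomo} and Wang \cite{wang}. The closest result to ours is a recent one of Heller and Heller \cite{HH}, who proved the non-algebraicity of Lawson's higher genus surfaces $\xi_{k,l}$.

In $\E^3$, Barbosa and do Carmo \cite{BdC} proved that spheres and cylinders are the only \emph{regular} algebraic surfaces with constant $H\neq 0$, and Sampaio \cite{sampaio} admitted certain singularities. These results rest on the theory of embedded surfaces. They do not apply to surfaces which cross themselves, such as the closed examples of Kapouleas \cite{kapouleas}.

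\subsection{Results of this article}
\subsubsection{Closed surfaces}
The main result is Theorem \ref{mainthm}. It implies:
\begin{quote}\emph{No closed immersed CMC surface of genus at least two in $\E^3$, $\SSS^3$ or $\HH^3$ is algebraic.}\end{quote}
Nothing is assumed about symmetry, embeddedness or the degree. The bound on the genus is sharp, because of Lawson's tori. The theorem itself is stronger: among the curvature and its derivatives, in the natural coordinates of the Hopf differential, there are always three algebraically independent functions.

\subsubsection{Surfaces with arbitrary singularities}
A small piece of an algebraic CMC surface can be continued to a closed one, possibly with branch points and points at infinity. This leads to Theorem \ref{localthm}:
\begin{quote}\emph{A connected algebraic CMC surface in $\SSS^3$ is part of a round sphere or of an immersed CMC torus. One in $\E^3$, with $H\neq0$, is part of a round sphere, a round cylinder or an immersed CMC torus.}\end{quote}
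We do not determine which immersed tori are algebraic, and in particular we leave open whether there are any in $\E^3$. Thus Problem \ref{problem1} is reduced, in $\E^3$ and $\SSS^3$, to surfaces which are known explicitly in terms of theta functions \cite{pinkallsterling, bobenko}.

\subsubsection{Embedded surfaces and the Bj\"orling problem}
For closed embedded surfaces in $\SSS^3$ the answer is complete (Corollary \ref{embcor}): the algebraic ones are the round spheres and the products of two circles. Hence an algebraic minimal hypercone in $\R^4$ which is smooth away from the origin is a hyperplane or the Clifford cone. We also find that the solutions of the Bj\"orling problem for a straight line, described in \cite{BD}, are all transcendental except for the cylinder.

\subsubsection{The method}
When $z$ and $\bar z$ are treated as independent variables $z$ and $w$, the extended frame becomes meromorphic on a product of two discs. If the surface is algebraic and $p$ is an umbilic, we show that the line $z=p$ is mapped to an algebraic curve. The normalized potential based at $p$ is then algebraic, and this forces it to be single valued on a finite cover of the surface. That is incompatible with the presence of the umbilic.

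The complexification is in the spirit of \cite{BD} and \cite{DKP}, and the link between the line $z=p$ and the normalized potential is Wu's formula \cite{wu}. The last step uses a version, for branched surfaces, of the theorem of Dorfmeister and Haak \cite{DH} that a surface with an umbilic has trivial isotropy under dressing, and a finiteness argument due to Uhlenbeck \cite{uhlenbeck}. We include proofs of both.

\section{The loop group formulation and its complexification}
\subsection{Branched CMC immersions}\label{branchsect}
Let $M$ be a connected Riemann surface, and let $f$ be a conformal branched immersion of $M$ into one of the space forms, with constant mean curvature $H$ and $\kappa:=H^2+c>0$. The map $f$ is real analytic, so locally it is the restriction to $w=\bar z$ of a holomorphic function of $(z,w)$. Its equation has the form $f_{zw}=\mathcal A f_z$, with $\mathcal A(z,w)$ a holomorphic matrix. Viewing this as a linear ODE in $w$, we get
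\begin{equation}\label{branch}
f_z=z^k g(z,w),\qquad g \text{ holomorphic},\quad g(0,0)\neq0 ,
\end{equation}
where $k\ge0$ is the branch order at $z=0$. In particular the unit normal $N$ is real analytic at branch points.

Write the metric as $4e^{2u}|\dd z|^2$, let $Q=\langle N,f_{zz}\rangle$, and put
\[
E=\kappa e^{2u},\qquad P=\tfrac12\sqrt\kappa\, Q,\qquad R=|P|^2/E^2 .
\]
The Codazzi equation says that $P\,\dd z^2$ is holomorphic, and the Gauss equation is
\begin{equation}\label{gauss0}
\tfrac12(\log E)_{z\bar z}=|P|^2/E-E .
\end{equation}
The function $R$ equals $1-K/\kappa$, where $K$ is the Gaussian curvature. By (\ref{branch}), $E$ is $|z|^{2k}$ times a positive analytic function, and $P$ vanishes to order at least $k$.

A \emph{local rotation} is a germ of a biholomorphism which fixes a point and has finite order greater than one. In a suitable coordinate it is $z\mapsto\eps z$, with $\eps\neq1$ a root of unity.

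\begin{defn}
The map $f$ is \emph{reduced} if there is no local rotation $\sigma$ with $f\circ\sigma=f$.
\end{defn}
Immersions are reduced. The condition serves to exclude branched coverings of spheres and tori.

Suppose $P\not\equiv0$. Near a point where $P\neq0$, choose a coordinate $\zeta$ with $P\,\dd z^2=\dd\zeta^2$. Let $\tau(f)$ be the transcendence degree over $\C$ of the field generated by the functions $\partial_\zeta^i\partial_{\bar\zeta}^jR$, for $i,j\geq0$. By analytic continuation it does not depend on the point.

\begin{lemma}\label{taulemma}
If $f$ is algebraic then $\tau(f)\leq2$.
\end{lemma}
\begin{proof}
Use two of the ambient coordinates, $x_1$ and $x_2$, as local parameters. Then $f$ is an algebraic function of $(x_1,x_2)$, and so are the coefficients of both fundamental forms. The vector fields $\partial_\zeta$ and $\partial_{\bar\zeta}$ are null vectors of the metric, normalized by means of the second fundamental form, so their coefficients are algebraic too. Hence every $\partial_\zeta^i\partial_{\bar\zeta}^jR$ is algebraic over $\C(x_1,x_2)$.
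\end{proof}

\subsection{The extended frame}
From now until the end of Section \ref{mainsect}, $M$ is closed of genus at least two, and $P\not\equiv0$. Write $M=D/\Gamma$, with $D$ the unit disc, and lift everything to $D$. The differential $P\,\dd z^2$ has zeros, and we fix one of them, $p\in D$.

Choose a holomorphic function $h$ on $D$ whose divisor is the branch divisor, and set $q=P/h$ and $G=E/|h|^2$. Then $q$ is holomorphic, and $G$ is positive and real analytic. We scale $h$ so that $G(p)=1$. Equation (\ref{gauss0}) becomes
\begin{equation}\label{gauss}
\tfrac12(\log G)_{z\bar z}=|q|^2/G-|h|^2G .
\end{equation}

Let $\Lambda$ be the group of loops $\SSS^1\to SL(2,\C)$, with absolutely convergent Fourier series, whose diagonal entries are even and whose off-diagonal entries are odd in $\lambda$. Let $\Lambda^+$ and $\Lambda^-$ be the subgroups of loops involving only non-negative, respectively non-positive, powers of $\lambda$. Let $\Lambda^+_*\subset\Lambda^+$ consist of the loops equal to $I$ at $\lambda=0$. Put
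\begin{equation}\label{UV}
U=\bbar G_z/2G & \lambda^{-1}h\\ \lambda^{-1}q & -G_z/2G\ebar,\qquad
V=-\lambda\bbar 0&\bar q/G\\ \bar hG&0\ebar .
\end{equation}
Equation (\ref{gauss}) is equivalent to $V_z-U_{\bar z}+[U,V]=0$, so there is a unique $F:D\to\Lambda$ with
\[
F^{-1}\dd F=U\,\dd z+V\,\dd\bar z,\qquad F(p)=I .
\]
The frame $\hat F=F\operatorname{diag}(G^{-1/4},G^{1/4})$ is unitary for $|\lambda|=1$. It is an extended frame of a harmonic map $D\to\SSS^2$ in the sense of \cite{DPW}.

For $\gamma\in\Gamma$ we have $\gamma^*(h\,\dd z)=m_\gamma h\,\dd z$, with $m_\gamma$ holomorphic and nowhere zero. Then $\gamma^*(q\,\dd z)=m_\gamma^{-1}q\,\dd z$ and $G\circ\gamma=|m_\gamma|^{-2}G$. Substituting in (\ref{UV}) gives
\begin{equation}\label{monodromy}
F(\gamma z)=\chi_\gamma F(z)k_\gamma(z),\qquad k_\gamma=\operatorname{diag}(m_\gamma^{-1/2},m_\gamma^{1/2}),
\end{equation}
for a loop $\chi_\gamma\in\Lambda$ which does not depend on $z$. The corresponding formula for $\hat F$ has a unitary diagonal factor in place of $k_\gamma$, so $\chi_\gamma$ is unitary.

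\subsection{Extension to the bidisc}
For a holomorphic function $\varphi$ on $D$, write $\tilde\varphi(w)=\overline{\varphi(\bar w)}$. The same notation is used for elements of $\Gamma$. We identify $D$ with the \emph{diagonal} $\{w=\bar z\}$ in $D\times D$. Real analytic functions on $D$ extend holomorphically to a neighbourhood of the diagonal, and identities between them persist.

We need two standard facts. First, an extended frame on the disc can be written as $\hat F=\Phi B_0$, with $\Phi:D\to\Lambda$ holomorphic and $B_0:D\to\Lambda^+$ \cite[\S4]{DPW}. Second, multiplication $\Lambda^-\times\Lambda^+_*\to\Lambda$ is a biholomorphism onto an open set, the \emph{big cell}. If a holomorphic map from a connected complex manifold into $\Lambda$ meets the big cell, then it lies in the big cell off a proper analytic subset, and the Fourier coefficients of its two factors are meromorphic. Indeed, the factors are found by inverting a holomorphic family of Toeplitz operators, which are Fredholm of index zero; see \cite[Ch.~8]{PS} and \cite[\S2]{DPW}.

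\begin{lemma}\label{extlemma}
There is an analytic set $Z\subset D\times D$, disjoint from the diagonal, such that $F$ extends holomorphically to the complement of $Z$. The function $G$ extends meromorphically to $D\times D$. At points outside $Z$,
\begin{equation}\label{plusminus}
F(z,w)^{-1}F(z',w)\in\Lambda^-,\qquad F(z,w)^{-1}F(z,w')\in\Lambda^+_* ,
\end{equation}
and $F(\gamma z,\tilde\gamma w)=\chi_\gamma F(z,w)k_\gamma(z)$.
\end{lemma}
\begin{proof}
By the first fact, $F=\Phi B$ with $B$ in $\Lambda^+$. Since $B^{-1}B_{\bar z}=V$ vanishes at $\lambda=0$, the matrix $B|_{\lambda=0}$ is holomorphic in $z$. Absorbing it into $\Phi$, we may assume that $B$ takes values in $\Lambda^+_*$. Taking the inverse conjugate transpose of $\hat F=\Phi B_0$, we also get $F=\Psi(\bar z)C$, with $\Psi$ holomorphic and $C$ in $\Lambda^-$.

So the holomorphic map $\Psi(w)^{-1}\Phi(z)$ equals $CB^{-1}$ on the diagonal, and lies in the big cell there. By the second fact, $B$ and $C$ extend to the complement of an analytic set $Z$ which misses the diagonal, and have meromorphic Fourier coefficients. Define
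\[
F(z,w)=\Phi(z)B(z,w)=\Psi(w)C(z,w).
\]
This gives (\ref{plusminus}). The lower left entry of $B^{-1}B_w$ is $-\lambda\tilde hG$ near the diagonal, which extends $G$. The last formula is the continuation of (\ref{monodromy}).
\end{proof}

The line $\{p\}\times D$ meets the diagonal, so it meets $Z$ in a discrete set. We can therefore define meromorphic 1-forms on $D$ by
\begin{equation}\label{alphabeta}
\alpha=\tilde h(w)\,G(p,w)\,\dd w,\qquad \beta=\frac{\tilde q(w)}{G(p,w)}\,\dd w .
\end{equation}
They are holomorphic near $\bar p$, and satisfy
\begin{equation}\label{potential}
\alpha\beta=\tilde P\,\dd w^2,\qquad F(p,w)^{-1}\dd F(p,w)=-\lambda\bbar0&\beta\\ \alpha&0\ebar .
\end{equation}
Up to complex conjugation, this is the normalized potential with base point $p$.

\section{Non-algebraicity of surfaces of higher genus}\label{mainsect}
We keep the notation above, and assume throughout this section that $f$ is reduced. The assumption is used through the following lemma, in which $E(z,w)=h(z)\tilde h(w)G(z,w)$.

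\begin{lemma}\label{rotlemma} $\,$
\begin{enumerate}
\item No local rotation in the variable $z$ preserves both $P\,\dd z^2$ and the forms $E(z,w)\,\dd z$, for all $w$ in an open set. The same holds with the roles of $z$ and $w$ exchanged.
\item No local rotation, about any point of $D$, preserves both $\alpha$ and $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1): Suppose that $\sigma$ is such a rotation. By the identity theorem it preserves $E(z,w)\,\dd z$ for all $w$. Since $E(z,w)=\overline{E(\bar w,\bar z)}$, the conjugate rotation $\tilde\sigma$ preserves $E(z,w)\,\dd w$. This symmetry also shows that the two statements are equivalent. On the diagonal, $\sigma$ thus preserves the metric and the Hopf differential. By Bonnet's theorem, $f\circ\sigma=T\circ f$ for an ambient isometry $T$ which carries $N$ to $N\circ\sigma$.

Take a local coordinate with $\sigma(z)=\eps z$. As $E$ is $z^kw^k$ times a unit, the invariance of $E\,\dd z$ gives $\eps^{k+1}=1$. Differentiating $f\circ\sigma=T\circ f$ and using (\ref{branch}), we see that $\dd T$ fixes $g(0,0)$. The real and imaginary parts of this vector span the tangent plane, and $T$ also fixes $f(0)$ and $N(0)$. So $T$ is the identity, and $f$ is not reduced.

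Item (2): Write
\[
G(z,w)=G(p,w)e^{S},\qquad S=\sum_{j\geq1}s_j(w)(z-p)^j .
\]
The $s_j$ are meromorphic on $D$, by Lemma \ref{extlemma}. Equation (\ref{gauss}) reads
\[
\tfrac12\,\partial_z(S_w\,\dd w)=q(z)e^{-S}\beta-h(z)e^{S}\alpha .
\]
Hence $\dd s_{j+1}$ is a combination of $\alpha$ and $\beta$ whose coefficients are polynomials in $s_1,\dots,s_j$. Suppose that a local rotation $\sigma$ preserves $\alpha$, $\beta$ and $s_1,\dots,s_j$. Then $s_{j+1}\circ\sigma-s_{j+1}$ is constant, and the constant is zero because $\sigma$ has finite order. By induction $\sigma$ preserves every $s_j$. So it preserves $E\,\dd w=h(z)e^S\alpha$ for $z$ near $p$, as well as $\tilde P\,\dd w^2=\alpha\beta$. This contradicts Item (1).
\end{proof}

\subsection{The potential at an umbilic}
The next lemma is the only step which uses a bound on $\tau(f)$.

\begin{lemma}\label{alglemma}
Suppose that $\tau(f)\leq2$. Then there are a compact Riemann surface $L$, meromorphic 1-forms $\alpha_L$ and $\beta_L$ on $L$, and a holomorphic map $\psi:D\to L$, with $\alpha=\psi^*\alpha_L$ and $\beta=\psi^*\beta_L$.
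\end{lemma}
\begin{proof}
The meromorphic function $r=\beta/\alpha$ is not constant. Otherwise $\alpha^2=r^{-1}\tilde P\,\dd w^2$ would vanish at $\bar p$, so that $\alpha=\dd(w^e)$, with $e\geq2$, in some local coordinate. A rotation of order $e$ would then preserve $\alpha$ and $\beta$, contrary to Lemma \ref{rotlemma}.

Choose a local coordinate $z$ centred at $p$ with $P\,\dd z^2=z^m\dd z^2$, where $m\geq1$. Let $k$ be the branch order at $p$. Let $W$ be a small disc close to $\bar p$, on which $\tilde P\neq0$, with a coordinate $\eta$ such that $\tilde P\,\dd w^2=\dd\eta^2$. For $z$ small and $w\in W$,
\begin{equation}\label{Rexp}
R=\frac{q\tilde q}{h\tilde hG^2}=a\,r(w)\,z^{m-2k}+\text{higher powers of }z,
\end{equation}
with a constant $a\neq0$.

Consider the field of Laurent series in $z^{1/2}$ whose coefficients are meromorphic on $W$. It carries the derivations $\delta=z^{-m/2}\partial_z$ and $\tilde\delta=\partial_\eta$, and the valuation $v$ given by the order in $z$. Let $\mathcal K$ be the subfield generated over $\C$ by all the $\delta^i\tilde\delta^jR$. The domain of these functions meets the diagonal in an open set, on which $\delta$ and $\tilde\delta$ become $\partial_\zeta$ and $\pm\partial_{\bar\zeta}$. So $\mathcal K$ has transcendence degree $\tau(f)\leq2$.

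\emph{We claim that $\mathcal K$ contains a non-zero element $t$ with $v(t)>0$.} If not, $v$ vanishes on all non-zero elements of $\mathcal K$. Then $m=2k$ by (\ref{Rexp}), so $k\geq1$ and $\delta z^i=iz^{i-(k+1)}$. If $R$ contained a power $z^i$ with $i$ not divisible by $k+1$, then $\delta^nR$ would have a pole for large $n$. Therefore $R$ is invariant under $z\mapsto\eps z$, where $\eps=e^{2\pi i/(k+1)}$. This rotation preserves $P\,\dd z^2=z^{2k}\dd z^2$, and also $E\,\dd z=(\tilde P/R)^{1/2}z^k\dd z$, because $R$ does not vanish at $z=0$. This contradicts Lemma \ref{rotlemma}, and proves the claim.

Now let $x_1,x_2\in\mathcal K$ have order zero. The three elements $x_1,x_2,t$ satisfy a non-trivial relation $\sum_i p_i(x_1,x_2)t^i=0$, with polynomials $p_i$. Dividing by a power of $t$, we may assume that $p_0$ is not the zero polynomial. The terms of order zero then show that the leading coefficients of $x_1$ and $x_2$ are algebraically dependent.

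We apply this to
\[
x_1=\begin{cases}R&\text{if }m=2k,\\ R^{m+2}(\delta R/R)^{2(m-2k)}&\text{if }m\neq2k,\end{cases}
\qquad x_2=\tilde\delta R/R .
\]
In the second case $\delta R/R=(m-2k)z^{-(m+2)/2}+\cdots$. So in both cases $x_1$ has order zero, and its leading coefficient is a non-zero constant times a positive power of $r$. The element $x_2$ has order zero and leading coefficient $r_\eta/r$. Hence $r$ and $r_\eta$ are algebraically dependent.

The function $y=\alpha/\dd r$ is meromorphic on $D$, and $y^2=1/(r\,r_\eta^2)$ on $W$. So $\C(r,y)$ is the function field of a compact Riemann surface $L$. The inclusion of this field in the meromorphic functions on $D$ defines $\psi$, and we take $\alpha_L=y\,\dd r$ and $\beta_L=r\alpha_L$.
\end{proof}

\begin{lemma}\label{indexlemma}
Suppose that $\tau(f)\leq2$. Then there is a subgroup $\Gamma_0\subset\Gamma$ of finite index such that $\tilde\gamma^*\alpha=\alpha$ and $\tilde\gamma^*\beta=\beta$ for all $\gamma\in\Gamma_0$.
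\end{lemma}
\begin{proof}
The map $\psi$ is unramified. For at a ramification point there would be a local rotation preserving $\psi$, and therefore $\alpha$ and $\beta$, contrary to Lemma \ref{rotlemma}.

For every $\gamma\in\Gamma$, the map $\psi\circ\tilde\gamma$ is thus a local biholomorphism. It pulls the quadratic differential $\alpha_L\beta_L$ back to $\tilde P\,\dd w^2$, since the latter is invariant under $\tilde\gamma$. As $\tilde P$ has a zero at $\bar p$, of order $m$ say, the point $\psi(\tilde\gamma\bar p)$ is one of the finitely many zeros of $\alpha_L\beta_L$. Once this zero is given, there are at most $m+2$ possible germs of $\psi\circ\tilde\gamma$ at $\bar p$, because the local automorphisms of $w^m\dd w^2$ fixing $0$ are the rotations by $(m+2)$-th roots of unity.

So there are only finitely many maps $\psi\circ\tilde\gamma$, and $\Gamma_0=\{\gamma:\psi\circ\tilde\gamma=\psi\}$ has finite index.
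\end{proof}

\subsection{The monodromy}
The following is the version of the isotropy theorem of \cite{DH} that we need.

\begin{lemma}\label{isolemma}
Let $b\in\Lambda$, and suppose that $F(p,w)^{-1}b\,F(p,w)\in\Lambda^-$ for all $w$ near $\bar p$. Then $b=\pm I$.
\end{lemma}
\begin{proof}
Let $\xi(w)$ be the trace-free part of $F(p,w)^{-1}bF(p,w)$, and suppose that $\xi\not\equiv0$. After multiplying by a power of $\lambda$ we have
\[
\xi=\sum_{j\geq0}\lambda^{-j}\bbar x_j&y_j\\ t_j&-x_j\ebar,\qquad (x_0,y_0,t_0)\not\equiv0,
\]
with coefficients holomorphic near $\bar p$. By (\ref{potential}), the equation $\dd\xi=[\xi,F^{-1}\dd F]$ says that $x_0=0$, that $y_0\alpha=t_0\beta$, and that
\begin{equation}\label{recursion}
\dd x_j=t_{j+1}\beta-y_{j+1}\alpha,\qquad \dd y_j=-2x_{j+1}\beta,\qquad \dd t_j=2x_{j+1}\alpha .
\end{equation}
Neither $y_0$ nor $t_0$ vanishes identically. Since $\det\xi$ is independent of $w$, the product $y_0t_0$ is a constant, which is therefore non-zero. So
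\[
\theta:=\alpha/t_0=\beta/y_0
\]
is holomorphic near $\bar p$. It vanishes at $\bar p$, because $\theta^2=\tilde P\,\dd w^2/(y_0t_0)$. Choose a local coordinate with $\theta=\dd(w^e)$, where $e\geq2$.

Substituting $\alpha=t_0\theta$ and $\beta=y_0\theta$ in (\ref{recursion}), we see that the algebra generated by all the $x_j,y_j,t_j$ is stable under $\varphi\mapsto\dd\varphi/\theta$. This derivation sends $w^i$ to $(i/e)w^{i-e}$. The algebra consists of holomorphic germs, so each of its elements must be a power series in $w^e$; otherwise repeated differentiation would produce a pole. Thus a rotation of order $e$ preserves $y_0$, $t_0$ and $\theta$, and hence $\alpha$ and $\beta$. This contradicts Lemma \ref{rotlemma}.

So $\xi\equiv0$, and $b$ is scalar.
\end{proof}

We come to the main result.

\begin{theorem}\label{mainthm}
Let $M$ be a closed Riemann surface of genus at least two. Let $f$ be a reduced conformal branched immersion of $M$ into $\E^3$, $\SSS^3$ or $\HH^3$, with constant mean curvature $H$ and $H^2+c>0$. Then $f$ is not totally umbilic, and $\tau(f)\geq3$. In particular, no open piece of $f(M)$ is algebraic.
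\end{theorem}
\begin{proof}
If $P\equiv0$, then $f$ is a holomorphic map onto a round sphere. Being reduced, it is unramified, which is impossible. So $P\not\equiv0$. By Lemma \ref{taulemma}, it remains to obtain a contradiction from $\tau(f)\leq2$. Let $\Gamma_0$ be given by Lemma \ref{indexlemma}.

\emph{Step 1: $\chi_\gamma=\pm I$ for all $\gamma\in\Gamma_0$.} We have $F(p,\bar p)=I$, so $F(p,w)\in\Lambda^+_*$ by (\ref{plusminus}). Its Maurer-Cartan form (\ref{potential}) is invariant under $\tilde\gamma$. Hence
\[
F(p,\tilde\gamma w)=\chi^+F(p,w)
\]
for a loop $\chi^+\in\Lambda^+_*$ independent of $w$. On the other hand, with $p'=\gamma^{-1}p$, Lemma \ref{extlemma} gives
\[
F(p,\tilde\gamma w)=\chi_\gamma F(p',w)k_\gamma(p').
\]
Both formulae hold for $w$ outside a discrete set. With $b=\chi_\gamma^{-1}\chi^+$, they and (\ref{plusminus}) imply
\[
F(p,w)^{-1}b\,F(p,w)=F(p,w)^{-1}F(p',w)k_\gamma(p')\in\Lambda^- .
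\]
By continuity the left hand side lies in $\Lambda^-$ for all $w$ near $\bar p$. Lemma \ref{isolemma} shows that $\chi_\gamma=\pm\chi^+$. So $\chi^+$ is unitary. A unitary loop in $\Lambda^+$ also lies in $\Lambda^-$, and is constant. Hence $\chi^+=I$.

\emph{Step 2: the contradiction.} Return to the diagonal. Write $F=\sum_n\lambda^nF_n$, $U=U_0+\lambda^{-1}U_{-1}$ and $V=\lambda V_1$. Then
\begin{equation}\label{shift}
\partial_zF_n-F_nU_0=F_{n+1}U_{-1},\qquad \partial_{\bar z}F_n=F_{n-1}V_1 .
\end{equation}
As $U_{-1}$ is holomorphic, all the $F_n$ solve the same linear elliptic system
\[
\partial_{\bar z}(\partial_zX-XU_0)=XV_1U_{-1}.
\]
By Step 1 they also satisfy $X(\gamma z)=\chi_\gamma X(z)k_\gamma(z)$ for $\gamma\in\Gamma_0$, where $\chi_\gamma=\pm I$ does not involve $\lambda$. Since $D/\Gamma_0$ is compact, the space of such solutions has finite dimension. So there is a non-trivial finite relation $\sum_nc_nF_n=0$, with constant coefficients.

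The determinants of $U_{-1}$ and $V_1$ are $-P$ and $-\bar P$, which vanish only on a discrete set. Applying (\ref{shift}) repeatedly, we obtain $\sum_nc_nF_{n+j}=0$ for every integer $j$. This says that $\big(\sum_nc_n\lambda^{-n}\big)F=0$, which is absurd because $F$ is invertible.
\end{proof}

A closed CMC surface in $\E^3$, $\SSS^3$ or $\HH^3$ always has $H^2+c>0$; when $c\leq0$ this follows by comparison with an enclosing sphere. Passing to the oriented double cover if necessary, we conclude:

\begin{corollary}
No closed immersed CMC surface with negative Euler characteristic in $\E^3$, $\SSS^3$ or $\HH^3$ is algebraic.
\end{corollary}

\section{Applications to singular surfaces, embedded surfaces and the Bj\"orling problem}
\subsection{Algebraic surfaces with arbitrary singularities}
We now make no global assumption.

\begin{theorem}\label{localthm}
Let $\Sigma$ be a connected immersed algebraic surface of constant mean curvature $H$, not necessarily complete.
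\begin{enumerate}
\item If $\Sigma$ lies in $\SSS^3$, then it is contained in a round sphere or in a compact immersed CMC torus.
\item If $\Sigma$ lies in $\E^3$ and $H\neq0$, then it is contained in a round sphere, a round cylinder or a compact immersed CMC torus.
\end{enumerate}
\end{theorem}

The proof needs two lemmas. They use standard facts about semialgebraic sets, for which we refer to \cite{BCR}. These sets can be triangulated, and the number of connected components is bounded in any semialgebraic family. A semialgebraic function of one variable has a Puiseux expansion at infinity. Passing to a double cover, we may assume that $\Sigma$ has a unit normal field.

\begin{lemma}\label{closelemma}
There are a closed connected oriented triangulated surface $M$ and a continuous semialgebraic map $f$ from $M$ to $\SSS^3$, respectively to $\E^3\cup\{\infty\}$, such that:
\begin{enumerate}
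\item $\Sigma\subset f(M)$, and only vertices can be mapped to $\infty$;
\item on $M\setminus f^{-1}(\infty)$, the map $f$ is a reduced conformal branched CMC $H$ immersion, for a suitable complex structure;
\item if $H\neq0$, then $f$ is injective on the union of the open triangles.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be the zero set of the defining polynomial, with $\infty$ added in the Euclidean case. Triangulate $X$ so that $\infty$ is a vertex, and the open edges and triangles are analytic submanifolds. Call a triangle with a choice of unit normal \emph{admissible} if it has constant mean curvature $H$. By analyticity, a triangle which overlaps $\Sigma$ is admissible.

Let $T$ be admissible, and let $e$ be one of its edges. We use Puiseux's theorem with a parameter \cite{pawlucki}. Near all but finitely many points of $e$, it provides analytic ambient coordinates in which $e$ is the $x_1$-axis and $T$ is a graph
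\[
x_3=\varphi(x_1,x_2)=\sum_{\nu\geq1}\varphi_\nu(x_1)x_2^\nu,\qquad x_2>0 .
\]
Here the series converges, and the exponents are rational with a common denominator. The condition $\nu\geq1$ is arranged by choosing which of the two transverse coordinates is called $x_2$.

The function $\varphi$ solves an elliptic equation $\sum a^{ij}\varphi_{x_ix_j}=a$, where $a^{ij}$ and $a$ are analytic in $(x,\varphi,\nabla\varphi)$. Suppose that a non-integer exponent occurs, and let $\nu$ be the smallest. The coefficient of $x_2^{\nu-2}$ in the equation is then $\nu(\nu-1)\varphi_\nu\,a^{22}|_{x_2=0}$, which is not identically zero. This is impossible, so $\varphi$ is analytic.

Refine the triangulation so that the exceptional points become vertices. Every admissible triangle now continues analytically across each of its open edges. The continuation lies in $X$, so it enters another admissible triangle adjacent to that edge. Glue the admissible triangles in pairs accordingly. The result is a closed oriented surface. Let $M$ be the component determined by $\Sigma$, and let $f$ be the natural map. Off the vertices, $f$ is an analytic CMC immersion. Item (1) holds by analytic continuation. Item (3) holds because, for $H\neq0$, at most one choice of normal on a triangle is admissible.

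Let $x$ be a vertex with $f(x)\neq\infty$. The part of its star where $|f-f(x)|<\rho$ has area $O(\rho^2)$, since the coordinate projections of a semialgebraic surface have bounded multiplicity. A logarithmic cut-off shows that this end is parabolic. So a punctured neighbourhood of $x$ is conformally a punctured disc. On the full disc, $f$ is a continuous, weakly conformal weak solution of the CMC equation with finite energy. It is therefore smooth \cite{gruter}, and is a branched immersion.

Finally, distinct points of the open triangles never have both the same image and the same normal. Hence $f$ is reduced.
\end{proof}

\begin{lemma}\label{endlemma}
In the Euclidean case, if a vertex of $M$ is mapped to $\infty$, then $\Sigma$ is contained in a round cylinder.
\end{lemma}
\begin{proof}
Scale so that $H=\frac12$. Let $\mathcal E$ be a small closed semialgebraic neighbourhood of the vertex, with the vertex removed. Then $f$ is a proper immersion of $\mathcal E$.

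\emph{Step 1: $R\to1$ at the vertex.} The Gauss map is semialgebraic, so its finite fibres have bounded cardinality, and $\int_{\mathcal E}|K|<\infty$. If the curvature were unbounded, the usual blow-up would give a complete minimal surface which is not a plane but has $K\equiv0$. So the curvature is bounded. Every smooth limit of translates of $\mathcal E$, along a divergent sequence of points, has $K\equiv0$. Hence $K\to0$, and $R=1-4K\to1$.

Near the vertex we can therefore use local coordinates $(x,y)$, unique up to translation and a common change of sign, in which the fundamental forms are
\[
e^{2\omega}(\dd x^2+\dd y^2),\qquad e^\omega(\sinh\omega\,\dd x^2+\cosh\omega\,\dd y^2).
\]
Here $R=e^{-4\omega}$, so $\omega\to0$, and the Gauss equation is $\Delta\omega+\sinh\omega\cosh\omega=0$. If $\omega\equiv0$ the surface is a cylinder. We suppose that $\omega\not\equiv0$ and seek a contradiction.

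\emph{Step 2: linearization.} Let $\mu(t)$ be the maximum of $|R-1|$ on the part of $\mathcal E$ where $|f|\geq t$. This function is positive and semialgebraic, so $\mu(t-l)/\mu(t)\to1$ as $t\to\infty$, for each fixed $l$. Choose divergent points $p_n$ with $|R(p_n)-1|=\mu(|f(p_n)|)$, and set $\eps_n=|\omega(p_n)|$.

Develop the coordinates $(x,y)$ around $p_n$. This gives maps $f_n$ and functions $\omega_n$ on discs exhausting $\R^2$, with $|\omega_n|\leq(1+o(1))\eps_n$ on compact sets. Along a subsequence, $\omega_n/\eps_n$ converges smoothly on compact sets to a function $\phi$ with
\[
\Delta\phi+\phi=0,\qquad |\phi|\leq|\phi(0)|=1 .
\]
Move the $f_n$ by isometries so that their positions and frames at the origin agree with those of $f_0=(\cos y,\sin y,x)$. The frame equations depend smoothly on $\omega$ and $\nabla\omega$, so
\begin{equation}\label{variation}
f_n=f_0+\eps_n\dot f+o(\eps_n)
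\end{equation}
smoothly on compact sets, for some smooth $\dot f$.

\emph{Step 3: periodicity.} Let $d$ be the degree of the defining polynomial. For large $n$, the pieces of $f_n$ near the points $(0,2\pi j)$, $0\leq j\leq d$, are all close to the same piece of the cylinder. A generic line close to the normal line meets each of them at the image of a point of an open triangle. It meets the algebraic surface in at most $d$ points, so two of these intersections coincide. By Lemma \ref{closelemma}(3), they come from the same point of $M$.

The two coordinate systems at this point differ by a translation, since the two differentials of $f_n$ are close. After passing to a subsequence, we obtain an integer $m\geq1$ and vectors $s_n\to0$ such that $f_n$ and $\omega_n$ are invariant under translation by $(0,2\pi m)+s_n$. In particular $\phi$ has period $2\pi m$ in $y$. Its Fourier coefficients satisfy $\phi_j''=(j^2/m^2-1)\phi_j$ and are bounded. So $\phi$ is a finite sum of trigonometric functions.

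\emph{Step 4: $\phi=\pm\cos y$.} Suppose that $\phi(\cdot,y_0)$ is not constant, for some $y_0$. Then it crosses some level $\ell$ transversally infinitely often. Let $\Pi$ be the plane containing the axis of the cylinder and the line $f_0(\R\times\{y_0\})$; it is transverse to the cylinder. The set $\{f_n\in\Pi,\ \omega_n=\eps_n\ell\}$ then has arbitrarily many isolated points, with distinct images, as $n\to\infty$. But the subsets of $\mathcal E$ defined by a plane and a value of $R$ form a semialgebraic family. This is a contradiction. So $\phi$ depends only on $y$, and $\phi=\pm\cos y$.

\emph{Step 5: the surface does not close.} Along $x=0$, the frame $X_1=e^{-\omega}f_x$, $X_2=e^{-\omega}f_y$, $N$ satisfies
\[
\partial_yX_1=\omega_xX_2,\qquad \partial_yX_2=-\omega_xX_1+\cosh\omega\,N,\qquad \partial_yN=-\cosh\omega\,X_2 .
\]
For $f_n$ we have $\partial_x\omega_n=o(\eps_n)$ and $\cosh\omega_n=1+o(\eps_n)$. So along this line the frames of $f_n$ and $f_0$ agree up to $o(\eps_n)$, and $\partial_y\dot f=\phi\,\partial_yf_0$. Integrating,
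\begin{equation}\label{period}
\dot f(0,y+2\pi m)-\dot f(0,y)=\pm(0,\pi m,0)\qquad\text{for all }y .
\end{equation}
On the other hand, the periodicity of $f_n$ and (\ref{variation}) give
\[
f_0(\cdot+s_n)-f_0+\eps_n\big(\dot f(\cdot+(0,2\pi m))-\dot f\,\big)=o(\eps_n).
\]
Hence $s_n=O(\eps_n)$, and the left hand side of (\ref{period}) is tangent to the cylinder at $f_0(0,y)$, for every $y$. At $y=\pi/2$ the right hand side is a non-zero normal vector. This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localthm}]
Take $f$ and $M$ from Lemma \ref{closelemma}. By Lemma \ref{endlemma} we may assume that $f$ omits $\infty$. Then $M$ has genus at most one, by Theorem \ref{mainthm}. If $P\equiv0$, the image is a round sphere. Otherwise $M$ is a torus and $P$ has no zeros. Since $P$ vanishes at every branch point, $f$ is an immersion.
\end{proof}

\subsection{Embedded surfaces in $\SSS^3$}
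Brendle \cite{brendle} proved that every embedded minimal torus in $\SSS^3$ is a Clifford torus. Andrews and Li \cite{AL} proved that every embedded CMC torus in $\SSS^3$ is a surface of revolution. With these results, the remaining case can be settled for embedded surfaces.

\begin{corollary}\label{embcor}
A closed, connected, embedded algebraic CMC surface in $\SSS^3$ is a round sphere or a product of two circles. If it is minimal, it is an equator or a Clifford torus.
\end{corollary}
\begin{proof}
By Theorem \ref{mainthm}, Hopf's theorem on CMC spheres, and \cite{AL}, we need only consider a torus of revolution
\[
\big(\sqrt t\,e^{i\varphi},\ \sqrt{1-t}\,e^{i\theta}\big)\in\C^2 ,
\]
where $t$ and $\theta$ are functions of the arc length along the profile curve. The CMC equation has the first integral $\sqrt t\,(1-t)\theta'=Ht+C$, for a suitable orientation and a constant $C$. It gives
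\[
(t')^2=4Y(t),\qquad Y(t):=t(1-t)-(Ht+C)^2 .
\]
The value $C=0$ corresponds to spheres, and constant $t$ corresponds to products of circles. In all other cases $Y$ has roots $0<t_1<t_2\leq1$, and
\[
\dd\theta=\pm\frac{(Ht+C)\,\dd t}{2(1-t)\sqrt{t\,Y(t)}} .
\]
If the surface is algebraic, then $e^{i\theta}$ is an algebraic function of $t$. Every period of $\dd\theta$ on the curve $y^2=tY(t)$ is then a rational multiple of $2\pi$, and so is real.

However, $Y<0$ on $[0,t_1)$. The function $Ht+C$ has no zero in this interval, since $Y\geq0$ at such a zero. So the period around $[0,t_1]$ is imaginary and non-zero, a contradiction. The last statement follows because the only minimal products of circles are the Clifford tori.
\end{proof}

Any two closed minimal surfaces in $\SSS^3$ intersect, so the link of a minimal hypercone in $\R^4$ which is smooth away from the origin is connected. If the cone is algebraic, it is therefore a hyperplane or congruent to $\{x_1^2+x_2^2=x_3^2+x_4^2\}$.

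\subsection{Solutions of the Bj\"orling problem}
Theorem \ref{localthm} gives tests for transcendence which can be read off from Bj\"orling data.

\begin{corollary}
Let $\Sigma\subset\E^3$ be a connected algebraic surface of constant mean curvature $H\neq0$. If $\Sigma$ has an umbilic, it is part of a round sphere. If $\Sigma$ contains a line segment, it is part of a round cylinder.
\end{corollary}
\begin{proof}
Cylinders and CMC tori have no umbilics. A line segment in a compact immersed analytic surface would extend to a complete geodesic. By analyticity this geodesic would be a whole line, which is impossible.
\end{proof}

In \cite[Theorem 4.1]{BD}, the CMC surfaces containing a line segment are parameterized by the angle $\theta_0$ of the normal along it. The normal of a cylinder is constant along each ruling. So the solution is algebraic if and only if $\theta_0$ is constant.

\end{document}
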